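\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem*{lemB}{Lemma B}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{ex}{Example}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\rn}{\mathbb{R}^n}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\fb}{\bar f}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator*{\osc}{osc}

\title{Characterization of the Lavrentiev gap\\ for scalar variational problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a necessary and sufficient condition for a bounded Sobolev function $u$ to be a limit of Lipschitz functions both in norm and in the energy
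\[\int_\Omega f(x,u,\nabla u)\,dx.\]
The dimension and the bounded open set $\Omega$ are arbitrary, and Dirichlet data may be prescribed. The Carath\'eodory integrand $f$ need not be convex, coercive, isotropic, doubling, or continuous in $x$. The condition is that, for some $h\in L^1$, no curve of the cone field dual to $\{f+|\xi|<h\}$ crosses the graph of $u$. It follows that smooth functions are dense in a doubling Musielak--Orlicz--Sobolev space exactly when Fuglede's theorem holds there. It also follows that the log-H\"older and balance conditions for density are needed only along a sequence of radii at each point, with no uniformity. The proof uses reachable sets, a limit curve argument and lattice operations.
\end{abstract}

\section{Introduction}

The purpose of this paper is to determine at which functions a scalar integral functional has a Lavrentiev gap. Many conditions are known to exclude the gap, and many examples show that it occurs. We prove a criterion that is both necessary and sufficient and requires no structure of the integrand.

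Let $\Omega\subset\rn$, $n\geq1$, be a bounded open set. We consider
\[F(u)=\int_\Omega f(x,u(x),\nabla u(x))\,dx,\]
where $f:\Omega\times\R\times\rn\to[0,\infty)$ has the following properties.
\begin{itemize}
\item[(F1)] $f(x,s,\xi)$ is Borel in $x$ and continuous in $(s,\xi)$.
\item[(F2)] For every $R>0$ the function $\sup_{|s|,|\xi|\leq R}f(\cdot,s,\xi)$ belongs to $L^1(\Omega)$.
\end{itemize}
Fix a closed, possibly empty, set $D\subset\partial\Omega$ and a bounded Lipschitz function $g:\rn\to\R$. Put
\[\cA=\{v:\rn\to\R\ \text{Lipschitz}:\ v=g\text{ on }D\}.\]
A function $u\in W^{1,1}(\Omega)$ with $F(u)<\infty$ is \emph{approximable} if there are $u_k\in\cA$ with $u_k\to u$ in $W^{1,1}(\Omega)$ and $F(u_k)\to F(u)$. Otherwise there is a \emph{Lavrentiev gap at $u$}. We write
\[\fb(x,s,\xi)=f(x,s,\xi)+|\xi|,\qquad \fb[v](x)=\fb(x,v(x),\nabla v(x)).\]

The criterion uses three notions. The parameter $s$ of a curve below is the height in $\rn\times\R$.
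\begin{itemize}
\item[(C1)] A \emph{level} is a Borel function $h:\rn\to[0,\infty]$ that is integrable over $\Omega$ and equals $\infty$ outside $\Omega$.
\item[(C2)] An \emph{$h$-curve} is a Lipschitz map $\gamma:[a,b]\to\rn$, $a<b$, such that for a.e.\ $s$ with $\gamma'(s)\neq0$ we have $h(\gamma(s))<\infty$ and
\[\xi\cdot\gamma'(s)\leq1\qquad\text{whenever}\qquad \fb(\gamma(s),s,\xi)<h(\gamma(s)).\]
\item[(C3)] A point $(x,s)$ is \emph{above} $u$ if $h(x)<\infty$ and $s>u(x)$, or if $x\in D$ and $s\geq g(x)$. It is \emph{below} $u$ if $h(x)<\infty$ and $s<u(x)$, or if $x\in D$ and $s\leq g(x)$. An $h$-curve \emph{crosses} $u$ if $(\gamma(a),a)$ is above $u$ and $(\gamma(b),b)$ is below $u$.
\end{itemize}
Thus an $h$-curve climbs at least as steeply as any affine function of energy density less than $h$. It crosses $u$ if the graph of $u$ overtakes it nevertheless.

\begin{theo}\label{theo:main}
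Suppose $f$ satisfies {\rm (F1)--(F2)}, $u\in W^{1,1}(\Omega)\cap L^\infty(\Omega)$ and $F(u)<\infty$. The following are equivalent.
\begin{itemize}
\item[\rm (i)] The function $u$ is approximable.
\item[\rm (ii)] There are $v_k\in\cA$ such that $v_k\to u$ a.e.\ in $\Omega$ and $\sup_k\fb[v_k]\in L^1(\Omega)$.
\item[\rm (iii)] There is a level $h$ such that no $h$-curve crosses $u$.
\end{itemize}
When they hold, the approximating sequence in {\rm (i)} can be chosen uniformly bounded.
\end{theo}

\begin{ex}
The two classical gaps are both produced by crossing curves. Let $h$ be any level.
\begin{itemize}
\item (Mani\`a \cite{Mania}.) Let $\Omega=(0,1)$, $f=(s^3-x)^2\xi^6$, $u=x^{1/3}$, and $g=u$ on $D=\{0,1\}$. Where $s^3\leq x/2$, the inequality $\fb<h$ forces $|\xi|\leq\rho(x):=(4h(x)/x^2)^{1/6}$. H\"older's inequality gives $S(x):=\int_0^x(1+\rho)\leq Cx^{1/2}$. Hence $S(x)^3\leq x/2$ on some $[0,x_0]$ with $h(x_0)<\infty$. The inverse of $S$ on this interval is an $h$-curve crossing $u$.
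\item (Zhikov \cite{Zh95}.) Let $\Omega$ be the unit disc and $f=|\xi|^{p(x)}$, with $p=p_2>2$ where $x_1x_2>0$ and $p=p_1\in(1,2)$ elsewhere. Let $u$ be a Lipschitz function of the angle, equal to $0$ in the third quadrant and to $1$ in the first. By H\"older's inequality, $\rho=1+h^{1/p_2}$ is integrable on almost every diameter through these quadrants. Take a piece of such a diameter around the origin, with $\int\rho<1/2$ and $h$ finite at its ends. Traverse it from the third quadrant with speed $1/\rho$, starting at $a=1/4$. This $h$-curve crosses $u$.
\end{itemize}
\end{ex}

\begin{rem}
Condition (iii) depends only on the convex hulls of the sublevel sets of $\fb$. Let $f_0$ also satisfy (F1)--(F2), and suppose that for some $C>0$ and all $x,s,t$
\[\{\xi:\fb_0(x,s,\xi)<t\}\subset\conv\{\xi:\fb(x,s,\xi)<Ct\}.\]
Then every $Ch$-curve for $f$ is an $h$-curve for $f_0$. So a bounded $u$ with $F(u)<\infty$ is approximable for $f$ as soon as it is approximable for $f_0$. For instance, take $f_0=|\xi|^p$ and $f=|\xi|^p+a(x,s)|\xi_1\xi_2|^q$, where $p,q\geq1$ are unrelated and $a\geq0$ is any bounded Carath\'eodory function. The two integrands agree on the coordinate axes, so the inclusion holds. Hence there is no gap at any bounded $u\in g+W^{1,p}_0(\Omega)$ of finite energy.
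\end{rem}

\begin{rem}
Let $u$ be unbounded with $F(u)<\infty$, and assume that $x\mapsto\sup_{|s|\leq|u(x)|}f(x,s,0)$ is integrable. This is automatic when $f$ does not depend on $s$. Then $u$ is approximable if and only if its truncations $T_ku=\max\{-k,\min\{u,k\}\}$ satisfy (iii) for all $k>\sup|g|$. Indeed, $T_ku\to u$ in norm and in energy. Conversely, Step~1 of Section~\ref{sec:proof} does not use boundedness, and truncating the sequence it provides gives (ii) for $T_ku$. Without such an assumption, approximation by bounded functions is a separate problem \cite{BMT}, which we do not treat.
\end{rem}

\subsubsection*{State of art}

The gap was discovered by Lavrentiev \cite{Lav} in dimension one. There it can occur for regular polynomial integrands \cite{BallMizel}, and it does not occur for autonomous ones \cite{ASC}. Buttazzo and Mizel \cite{BM} interpreted it as a term in the relaxed functional and represented that term, for a class of one-dimensional problems, through the value function.

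In higher dimensions the dependence on $x$ alone can create a gap, as shown by Zhikov \cite{Zh95}, by Esposito, Leonetti and Mingione \cite{ELM}, and by Balci, Diening and Surnachev \cite{BDS}. Bousquet \cite{Bous} excluded it for autonomous convex integrands. For non-autonomous and non-convex integrands, Borowski, Bousquet, Chlebicka, Lledos and Miasojedow \cite{BBCLM} exclude it under conditions that balance the oscillation in $x$ against the growth in $\xi$. Such conditions can be sharp for a class of integrands, but they are not necessary for a given integrand or a given function. To our knowledge, no necessary and sufficient condition was available for general $f(x,u,\nabla u)$ in several dimensions.

\subsubsection*{Density in Musielak--Orlicz spaces}

Let $\vp:\Omega\times[0,\infty)\to[0,\infty)$ satisfy the following.
\begin{itemize}
\item[($\Phi$)] $\vp$ is Borel in $x$ and convex in $t$, $\vp(x,0)=0$, $\vp(x,2t)\leq C\vp(x,t)$, $\inf_x\vp(x,1)>0$, and $\vp(\cdot,1)\in L^1(\Omega)$.
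\end{itemize}
We denote by $H^{1,\vp}(\Omega)$ the closure of $C^\infty(\Omega)\cap W^{1,\vp}(\Omega)$ in $W^{1,\vp}(\Omega)$. The remaining terms are defined in Section~\ref{sec:prel}.

\begin{theo}\label{theo:fug}
Suppose $\vp$ satisfies $(\Phi)$ and $u\in W^{1,\vp}(\Omega)$. The following are equivalent.
\begin{itemize}
\item[\rm (a)] $u\in H^{1,\vp}(\Omega)$.
\item[\rm (b)] Some representative of $u$ is absolutely continuous on $\vp$-almost every curve.
\item[\rm (c)] There is a Borel function $G:\Omega\to[0,\infty]$ in $L^\vp(\Omega)$ such that $|u(x)-u(y)|\leq\int_\gamma G$ whenever $G(x),G(y)<\infty$ and $\gamma$ is a rectifiable curve joining $x$ to $y$ in $\Omega$.
\end{itemize}
\end{theo}

So smooth functions are dense if and only if Fuglede's theorem holds in $W^{1,\vp}(\Omega)$. That density implies Fuglede's theorem is due to Harjulehto, H\"ast\"o and Martio \cite{HHM} and to Juusti \cite{Juusti}. The equivalence was suggested by Eriksson-Bique among the further questions of \cite{EB}. For a constant exponent on metric measure spaces, the counterpart of (c)$\Rightarrow$(a) is proved in \cite{AGS,EB}.

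The criterion also yields explicit density results that mollification at a fixed scale does not give.

\begin{theo}\label{theo:liminf}
Let $n\geq2$. Suppose $\vp$ satisfies $(\Phi)$ and $t\mapsto t^{-p}\vp(x,t)$ is nondecreasing for some $p>1$ and all $x$. Put $\sigma=\min\{1,\frac{n-1}{p-1}\}$. Assume that
\begin{equation}\label{B}
\liminf_{r\to0}\ \sup\left\{\frac{\vp(x,t)}{\vp(y,t)}:\ x,y\in B(z,r),\ 1\leq t\leq r^{-\sigma}\right\}<\infty\qquad\text{for every }z\in\Omega.
\end{equation}
Then $H^{1,\vp}(\Omega)=W^{1,\vp}(\Omega)$.
\end{theo}

\begin{ex}
Smooth functions are dense in the following cases.
\begin{itemize}
\item $\vp=t^{p(x)}$, where $p$ is Borel, $1<\inf p\leq\sup p<\infty$, and
\[\liminf_{r\to0}\ \log(1/r)\osc_{B(z,r)}p<\infty\qquad\text{for every }z\in\Omega.\]
\item $\vp=t^p+a(x)t^q$, where $a\geq0$ is bounded and Borel, $1<p\leq q\leq p+\alpha\max\{1,\frac{p-1}{n-1}\}$, and $\liminf_{r\to0}r^{-\alpha}\osc_{B(z,r)}a<\infty$ for every $z\in\Omega$.
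\end{itemize}
\end{ex}

The range of $t$ in \eqref{B} is that of H\"ast\"o and Ok \cite{HO}, who improved \cite{BGS}. It is optimal for double phase growth by \cite{BDS}. These density theorems require one constant for all small balls. In \eqref{B} the constant and the radii depend arbitrarily on the point, and nothing is assumed at the other radii. Theorem~\ref{theo:liminf} does not cover the anisotropic integrands of \cite{BBCLM}, nor Zhikov's double logarithmic refinement \cite{Zh06} of the uniform log-H\"older condition.

\subsubsection*{Our approach}

We obtain an approximating function as the lower boundary of the set reached by curves that start above $u$. For a norm of the gradient this is the construction by path integrals used by Ziemer \cite{Ziemer}, Cheeger \cite{Cheeger} and Eriksson-Bique \cite{EB}. Since $f$ depends on $u$, we work with cones in $\rn\times\R$, and the compactness step is a version of the limit curve lemma for cone fields \cite{BS}.

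Three further difficulties arise. The cones are merely measurable, so we enlarge $\{\fb<h\}$ to an open set at an integrable cost. The construction only places the gradient in a convex hull, which we correct with the pyramids of Cellina \cite{Cellina}. Finally, convex combinations are not available to upgrade the convergence. We use maxima and minima of the approximating functions instead.

\section{Preliminaries}\label{sec:prel}

This section fixes notation and states two lemmas. Their proofs and the classical results we quote are in the appendices.

\subsubsection*{Classes of functions}

Under $(\Phi)$, the space $L^\vp(\Omega)$ consists of the measurable $w$ with $\int_\Omega\vp(x,|w|)\,dx<\infty$, and carries the Luxemburg norm. We have $L^\infty\subset L^\vp\subset L^1$, and $w_k\to0$ in norm if and only if $\int_\Omega\vp(x,|w_k|)\,dx\to0$. The space $W^{1,\vp}(\Omega)$ consists of the $u\in W^{1,1}(\Omega)$ with $u,|\nabla u|\in L^\vp(\Omega)$.

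The symbol $\int_\gamma G$ denotes the integral with respect to arc length. A property holds on \emph{$\vp$-almost every curve} if there is a Borel $G\geq0$ in $L^\vp(\Omega)$ such that it holds on every curve $\gamma:[0,\ell]\to\Omega$, parametrized by arc length, with $\int_\gamma G<\infty$. Equivalently, the exceptional curves have zero $\vp$-modulus \cite{Juusti}.

We often use that the gradients of two Sobolev functions agree a.e.\ on the set where the functions agree.

\subsubsection*{Comments on the assumptions}

Condition (F2) says that
\[\fb_R:=\sup_{|s|,|\xi|\leq R}\fb(\cdot,s,\xi)\in L^1(\Omega)\qquad\text{for every }R.\]
It gives Lipschitz functions finite energy and does not restrict the growth of $f$.

Increasing $h$ can only remove crossing curves. Since $h$ may be set to $\infty$ on a Borel null set, (iii) does not depend on the representative of $u$. We always take a Borel representative, and a bounded one if $u\in L^\infty$.

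\subsubsection*{Main tools}

For $S\subset\rn\times\R\times\rn$ we write $S(x,s)=\{\xi:(x,s,\xi)\in S\}$. The first lemma is a set-valued form of the Vitali--Carath\'eodory theorem.

\begin{lem}[Open enlargement]\label{lem:open}
Let $h$ be a level and $R>0$. There are an open set $O\subset\rn\times\R\times\rn$ and $H\in L^1(\Omega)$ with the following properties.
\begin{itemize}
\item[\rm (O1)] $(x,s,\xi)\in O$ if $h(x)=\infty$, and also if $x\in\Omega$ and $\fb(x,s,\xi)<h(x)$.
\item[\rm (O2)] $(x,s,\xi)\in O$ if $|s|\leq R$ and $|\xi|\leq R$.
\item[\rm (O3)] $\fb(x,s,\xi)\leq H(x)$ if $x\in\Omega$ and $(x,s,\xi)\in O$.
\end{itemize}
\end{lem}

\begin{lem}[Removal of the convex hull]\label{lem:pyr}
Let $O$ be open and let $H\in L^1(\Omega)$ satisfy {\rm (O3)}. Suppose $v\in\cA$ and $\nabla v(x)\in\conv O(x,v(x))$ for a.e.\ $x\in\Omega$. Then for every $\ve>0$ there is $w\in\cA$ such that
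\[v\leq w\leq v+\ve,\qquad\int_\Omega(\fb[w]-H)_+\,dx\leq\ve.\]
\end{lem}

\section{The main proof}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Step~1 proves (i)$\Rightarrow$(ii), Step~2 proves (ii)$\Rightarrow$(iii), Steps~3 and~4 prove (iii)$\Rightarrow$(ii), and Step~5 proves (ii)$\Rightarrow$(i). Fix
\[R>1+\sup|u|+\sup|g|+\Lip g.\]

\textbf{Step 1. Domination.}
Let $u_k$ approximate $u$. Along a subsequence, $\fb[u_k]\to\fb[u]$ a.e. These functions are nonnegative and their integrals converge, so they converge in $L^1(\Omega)$. A further subsequence has an integrable majorant, which gives (ii).

\medskip

\textbf{Step 2. Lipschitz graphs are barriers.}
Assume (ii) and put $H=\sup_k\fb[v_k]$. Let $N\subset\Omega$ be a Borel null set outside which every $v_k$ is differentiable and $v_k\to u$. For $\delta_k\in(0,1)$ and $x\in\Omega\setminus N$ set
\[h_k(x)=\sup_{|s-v_k(x)|\leq\delta_k}\fb\big(x,s,(1+\delta_k)\nabla v_k(x)\big).\]
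For fixed $k$, (F1), (F2) and dominated convergence show that $h_k\to\fb[v_k]$ in $L^1(\Omega)$ as $\delta_k\to0$. Choose $\delta_k$ with $\int_\Omega(h_k-H)_+\leq2^{-k}$. Then $h=1+\sup_kh_k$ on $\Omega\setminus N$, extended by $\infty$, is a level.

Suppose an $h$-curve $\gamma:[a,b]\to\rn$ crosses $u$. For large $k$, the Lipschitz function $d(s)=s-v_k(\gamma(s))$ satisfies $d(a)\geq0\geq d(b)$. For a.e.\ $s$ with $|d(s)|\leq\delta_k$ there are two cases. If $\gamma'(s)=0$, then $d'(s)=1$. Otherwise $\gamma(s)\in\Omega\setminus N$, and (C2) applies to $\xi=(1+\delta_k)\nabla v_k(\gamma(s))$, so that
\[d'(s)=1-\nabla v_k(\gamma(s))\cdot\gamma'(s)\geq\frac{\delta_k}{1+\delta_k}.\]
Hence $d$ is strictly increasing near each of its zeros. As $d(a)\geq0$, it is positive immediately to the right of $a$ and can have no first zero in $(a,b]$. This contradicts $d(b)\leq0$.

\medskip

\textbf{Step 3. Limit curves.}
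Assume (iii), and take $O$ and $H$ from Lemma~\ref{lem:open}. For $S\subset O$, an \emph{$S$-curve} is a Lipschitz map $\gamma:[a,b]\to\rn$, with $-R\leq a\leq b\leq R$, such that for a.e.\ $s$
\[\xi\cdot\gamma'(s)\leq1\qquad\text{for all }\xi\in S(\gamma(s),s).\]
By (O1), an $O$-curve with $a<b$ is an $h$-curve.

Choose increasing compact sets $C_i\subset O$ whose interiors cover $O$, and put
\[S_i=C_i\cup\{(x,s,\xi):|s|\leq R,\ |\xi|\leq R\}.\]
The set $S_i$ is closed and contained in $O$, and $|\xi|\leq\Lambda_i$ on $S_i$ for some $\Lambda_i<\infty$. Every $S_i$-curve has speed at most $1/R$. Every curve on a subinterval of $[-R,R]$ with speed at most $1/\Lambda_i$ is an $S_i$-curve.

Fix $\ve\in(0,1)$. By Lusin's theorem there is a compact $K\subset\{h<\infty\}\subset\Omega$ such that $u|_K$ is continuous and $|\Omega\setminus K|<\ve$. On the compact set $X=K\cup D$ define continuous functions
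\[u^\pm=u\pm\ve\ \text{ on }K,\qquad u^\pm=g\ \text{ on }D.\]
We claim that for some $i$ there is no $S_i$-curve with
\begin{equation}\label{cross}
\gamma(a),\gamma(b)\in X,\qquad a\geq u^+(\gamma(a)),\qquad b<u^-(\gamma(b)).
\end{equation}

Suppose that for every $i$ there is such a curve $\gamma_i:[a_i,b_i]\to\rn$. Its endpoints cannot both lie in $D$, since then
\[b_i-a_i<g(\gamma_i(b_i))-g(\gamma_i(a_i))\leq\frac{\Lip g}{R}\,(b_i-a_i)\leq b_i-a_i.\]
Extend $\gamma_i$ by constants to $[-R,R]$. By the Arzel\`a--Ascoli theorem we may assume that $a_i\to a$, $b_i\to b$ and $\gamma_i\to\gamma$ uniformly. Then $\gamma(a),\gamma(b)\in X$, at least one of these points lies in $K$, and
\begin{equation}\label{cross2}
a\geq u^+(\gamma(a)),\qquad b\leq u^-(\gamma(b)).
\end{equation}
Since $u^+>u^-$ on $K$, we have $a<b$.

Let $s\in(a,b)$ be a point of differentiability of $\gamma$, and let $\xi\in O(\gamma(s),s)$. The point $(\gamma(s),s,\xi)$ is interior to some $C_j$. So there is $\delta>0$ such that $(\gamma_i(t),t,\xi)\in S_i$ for all $t\in[s,s+\delta]\subset[a_i,b_i]$ and all large $i$. Integration gives
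\[\xi\cdot(\gamma_i(t)-\gamma_i(s))\leq t-s\qquad\text{for }t\in[s,s+\delta].\]
Letting $i\to\infty$ and then $t\to s$, we get $\xi\cdot\gamma'(s)\leq1$. Thus $\gamma|_{[a,b]}$ is an $O$-curve, hence an $h$-curve. By \eqref{cross2} it crosses $u$. This contradicts (iii) and proves the claim.

\medskip

\textbf{Step 4. The boundary of the reachable set.}
Fix $i$ as in the claim. Call $(x,b)$ \emph{reachable} if there is an $S_i$-curve $\gamma:[a,b]\to\rn$ with $\gamma(a)\in X$, $a\geq u^+(\gamma(a))$ and $\gamma(b)=x$. Define
\[v(x)=\inf\big(\{R\}\cup\{b:(x,b)\text{ is reachable}\}\big),\qquad x\in\rn.\]
Curves with $a=b$ show that $v\leq u^+$ on $X$, and the claim shows that $v\geq u^-$ on $X$. Appending to a curve a segment of speed $1/\Lambda_i$ gives
\[v(y)\leq v(x)+\Lambda_i|x-y|.\]
If the height would exceed $R$, this bound follows from $v\leq R$ instead. Therefore $v\in\cA$ and $|v-u|\leq\ve$ on $K$.

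We show that at every point of differentiability
\begin{equation}\label{incl}
\nabla v(x)\in\conv S_i(x,v(x))\subset\conv O(x,v(x)).
\end{equation}
If $v(x)=R$, then $\nabla v(x)=0$ and \eqref{incl} holds. Let $v(x)<R$ and suppose that \eqref{incl} fails. The set $S_i(x,v(x))$ is compact and contains a ball about the origin. By separation and scaling, there is $\eta\in\rn$ with
\[\xi\cdot\eta<1<\nabla v(x)\cdot\eta\qquad\text{for all }\xi\in S_i(x,v(x)).\]
Since $S_i$ is closed and $|\xi|\leq\Lambda_i$ on it, we have $\xi\cdot\eta<1$ for all $\xi\in S_i(y,s)$ and all $(y,s)$ near $(x,v(x))$. Let $t>0$ be small and let $(x,b)$ be reachable with $b$ close to $v(x)$. Then $s\mapsto x+(s-b)\eta$ is an $S_i$-curve on $[b,b+t]$, so $(x+t\eta,b+t)$ is reachable. It follows that $v(x+t\eta)\leq v(x)+t$ for small $t>0$. This gives $\nabla v(x)\cdot\eta\leq1$, a contradiction.

Now carry out this construction with $\ve=2^{-k}$ and apply Lemma~\ref{lem:pyr}. Note that $O$ and $H$ do not depend on $\ve$. We obtain $v_k\in\cA$ with
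\[\big|\{x\in\Omega:|v_k-u|>2^{1-k}\}\big|<2^{-k},\qquad\int_\Omega(\fb[v_k]-H)_+\,dx\leq2^{-k}.\]
Hence $v_k\to u$ a.e., and $\sup_k\fb[v_k]\leq H+\sum_k(\fb[v_k]-H)_+$ is integrable. This is (ii).

\medskip

\textbf{Step 5. Convergence of gradients.}
Assume (ii). Replacing $v_k$ by $T_Rv_k$, we may assume that $|v_k|\leq R$. Choose $H\in L^1(\Omega)$ that dominates $\fb[u]$ and every $\fb[v_k]$.

Fix $\ve>0$. By (T1) of Appendix~B there is a bounded Lipschitz function $\psi$ on $\rn$ such that $Z=\{x\in\Omega:u=\psi\}$ satisfies $\int_{\Omega\setminus Z}H<\ve$. Put $L=1+\sup|\psi|+\Lip\psi$. Split $Z$ into three parts:
\begin{itemize}
\item $Z^+$, where $v_k>\psi$ for infinitely many $k$;
\item $Z^0$, where $v_k=\psi$ for all large $k$;
\item the remainder $Z^-$, where necessarily $v_k<\psi$ for infinitely many $k$.
\end{itemize}
By Egorov's theorem and inner regularity, there are $k_0$ and compact sets $K^\pm\subset Z^\pm$, $K^0\subset Z^0$, with union $K$, such that
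\[v_k\to\psi\text{ uniformly on }K,\qquad v_k=\psi\text{ on }K^0\text{ for }k\geq k_0,\qquad\int_{Z\setminus K}(H+\fb_L)\,dx<\ve.\]
Let $\chi:\rn\to[-1,1]$ be Lipschitz, with $\chi=\pm1$ on $K^\pm$ and $\chi=0$ on $K^0$.

Fix $k\geq k_0$. The open sets $\{v_j>\psi\}$, $j\geq k$, cover $K^+$, and the open sets $\{v_j<\psi\}$, $j\geq k$, cover $K^-$. By compactness there are $J\geq k$ and $c_k\in(0,1/k)$ such that
\[\overline v_k:=\max_{k\leq j\leq J}v_j\geq\psi+c_k\ \text{ on }K^+,\qquad\underline v_k:=\min_{k\leq j\leq J}v_j\leq\psi-c_k\ \text{ on }K^-.\]
These inequalities persist when $J$ increases, so we may also assume that $|v_J-\psi|\leq c_k$ on $K$. With $\psi_k=\psi+c_k\chi$ we then have $\underline v_k\leq\psi_k\leq\overline v_k$ on all of $K$. Define
\[u_k=\min\{\overline v_k,\max\{\underline v_k,\psi_k\}\}.\]
Since $\underline v_k\leq u_k\leq\overline v_k$, we have $u_k\in\cA$, $|u_k|\leq R$, and $u_k\to u$ a.e.\ and in $L^1(\Omega)$.

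On $K$ we have $u_k=\psi_k$ and $u=\psi$. By dominated convergence,
\[\nabla u_k\to\nabla u\quad\text{and}\quad f(x,u_k,\nabla u_k)\to f(x,u,\nabla u)\qquad\text{in }L^1(K).\]
At every point, $u_k$ equals $\psi_k$ or one of $v_k,\dots,v_J$. So for large $k$
\[\fb[u_k]\leq H+\fb_L\one_{\{u_k=\psi_k\}}\qquad\text{a.e.\ in }\Omega.\]
The indicator tends to zero a.e.\ on $\Omega\setminus Z$, because $u_k\to u$ and $\psi_k\to\psi\neq u$ there. Consequently
\[\limsup_{k\to\infty}\int_{\Omega\setminus K}\fb[u_k]\,dx\leq2\ve,\qquad\int_{\Omega\setminus K}\fb[u]\,dx\leq2\ve.\]
We conclude that $\limsup_k\big(\|u_k-u\|_{W^{1,1}(\Omega)}+|F(u_k)-F(u)|\big)\leq4\ve$. As $\ve$ is arbitrary, (i) holds with a sequence bounded by $R$.
\end{proof}

\section*{Appendix A}

\begin{proof}[Proof of Lemma~\ref{lem:open}]
Let $(Q_j)_{j\geq1}$ be a base of $\R\times\rn$ consisting of bounded open sets. The functions $m_j=\sup_{(s,\xi)\in Q_j}\fb(\cdot,s,\xi)$ are Borel and integrable on $\Omega$. Put
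\[E_j=(\rn\setminus\Omega)\cup\{x\in\Omega:m_j(x)\leq h(x)\}.\]
The finite measure $m_j\one_\Omega\,dx$ is outer regular, so there are open sets $U_j\supset E_j$ with $\int_{U_j\setminus E_j}m_j\leq2^{-j}$. Define
\[O=\{(x,s,\xi):|s|,|\xi|<2R\}\cup\bigcup_j(U_j\times Q_j),\qquad H=h+\fb_{2R}+\sum_jm_j\one_{U_j\setminus E_j}.\]
Then $H\in L^1(\Omega)$, and (O2) and (O3) hold. If $h(x)=\infty$, then $x$ lies in every $E_j$. If $\fb(x,s,\xi)<h(x)$, continuity gives $Q_j\ni(s,\xi)$ with $x\in E_j$. This proves (O1).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pyr}]
Choose a compact $K\subset\Omega$ with $\int_{\Omega\setminus K}\fb[v]\leq\ve$, at each point of which $v$ is differentiable and satisfies the inclusion.

Let $y\in K$. The set $O(y,v(y))$ is open, so it contains finitely many vectors $\xi_l$ whose convex hull has $\nabla v(y)$ in its interior. Put $P(x)=v(y)+\min_l\xi_l\cdot(x-y)$. Since $v$ is differentiable at $y$ and $O$ is open, there are $c\in(0,1)$ and $\rho\in(0,\ve)$ such that $B(y,\rho)\subset\Omega$ and, for $x\in B(y,\rho)$,
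\[P(x)\leq v(x)-c|x-y|,\qquad(x,s,\xi_l)\in O\quad\text{for all }l\text{ and }|s-v(x)|\leq\rho.\]
Let $w_y=\max\{v,P+c\rho/2\}$ in $B(y,\rho)$ and $w_y=v$ elsewhere. Then $w_y=v$ outside $B(y,\rho/2)$, so $w_y\in\cA$, and $v\leq w_y\leq v+\rho$. The open set $\{w_y>v\}$ contains $y$, and $(x,w_y(x),\nabla w_y(x))\in O$ a.e.\ on it.

Cover $K$ by finitely many of these open sets, and let $w$ be the maximum of the corresponding functions $w_y$. By (O3), $\fb[w]\leq H$ a.e.\ on $\{w>v\}\supset K$. On the rest of $\Omega$ we have $\fb[w]=\fb[v]$ a.e. The lemma follows.
\end{proof}

\section*{Appendix B}

We use the following known results. Here $\cM$ is the uncentred Hardy--Littlewood maximal operator, applied to functions extended by zero, and $u_B$ is the mean of $u$ over $B$.

\begin{itemize}
\item[(T1)] (Lusin property, see \cite[Chapter~6]{EG}.) If $u\in W^{1,1}(\Omega)$ and $\ve>0$, there is $\psi\in C^1_c(\rn)$ with $|\{x\in\Omega:u\neq\psi\}|<\ve$. Hence there are disjoint compact sets $Z_j$ covering almost all of $\Omega$, and $\psi_j\in C_c^1(\rn)$, with $u=\psi_j$ and $\nabla u=\nabla\psi_j$ on $Z_j$.
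\item[(T2)] If $B$ is a ball and $u\in W^{1,1}(B)$, then $|u(x)-u_B|\leq C_n\int_B|\nabla u(y)|\,|x-y|^{1-n}dy$ at every Lebesgue point $x\in B$ of $u$.
\item[(T3)] The operator $\cM$ is bounded on $L^p$ for $p>1$. If $\kappa\geq0$ is radially nonincreasing with integral one, then $\kappa*|w|\leq\cM w$ everywhere.
\item[(T4)] (H\"ast\"o and Ok \cite[Lemma~1.1]{HO}.) Let $p>n$ and let $u\in W^{1,p}(\rn)$ have compact support. There are $u_k\in W^{1,p}(\rn)\cap C^{0,(p-n)/(p-1)}(\rn)$ such that $|u_k|\leq|u|$, $u_k\to u$ uniformly, and $\nabla u_k=\one_{\rn\setminus A_k}\nabla u$ with $|A_k|\to0$.
\end{itemize}

The next lemma is what allows the radii in \eqref{B} to depend on the point. It is in the spirit of the lower limit definition of quasiconformality of Heinonen and Koskela \cite{HK}. The points $t_c$ in its proof go back to Kolyada \cite{Kol}.

\begin{lemB}
Let $I$ be a bounded open interval, $w:I\to\R$ a bounded Borel function, and $k:I\to[1,\infty]$ an integrable function. Assume the following.
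\begin{itemize}
\item[\rm 1.] There are disjoint, relatively closed sets $T_j$ covering almost all of $I$, and Lipschitz functions $w_j$, such that $w=w_j$ on $T_j$ and $|w_j'|\leq k$ a.e.\ on $T_j$.
\item[\rm 2.] For every $t_0\in I$ there are $m(t_0)<\infty$ and arbitrarily small $r>0$ such that
\[|w(t)-w(t')|\leq m(t_0)\,r\,(k(t)+k(t'))\qquad\text{for all }t,t'\in(t_0-r,t_0+r).\]
\end{itemize}
Then $\operatorname{ess\,sup}w-\operatorname{ess\,inf}w\leq\int_Ik$.
\end{lemB}

\begin{proof}
Let $Y$ be the set of numbers strictly between $\operatorname{ess\,inf}w$ and $\operatorname{ess\,sup}w$ that lie in no $w(T_j)$. It is a Borel set and $|w^{-1}(Y)|=0$. Since $\sum_j|w(T_j)|\leq\int_Ik$, it suffices to show that $|Y|=0$.

By (T3), $k^*=(\cM(k^{1/2}))^2$ is integrable. So $\nu(E)=\int_{w^{-1}(E)}k^*\,dt$ is a finite Borel measure on $\R$, and $\nu(Y)=0$.

Fix $c\in Y$ and let $E=\{w>c\}$. Both $E$ and $I\setminus E$ have positive measure. Sliding a short interval between density points of these two sets, we find a compact interval in $I$ of which $E$ occupies exactly half. Sliding again, every such interval contains one of half the length with the same property. Let $t_c$ be the common point of the resulting nested sequence. For all small $r$, each of $E$ and $I\setminus E$ has measure at least $r/4$ in $J=(t_c-r,t_c+r)$.

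For an integer $m\geq1$ put $Y_m=\{c\in Y:m(t_c)\leq m\}$. Let $c\in Y_m$, and let $r$ be a small radius given by assumption~2 at $t_c$. Set
\[\lambda=\Big(\frac{16}{|J|}\int_Jk^{1/2}\,dt\Big)^2,\qquad J'=\{t\in J:k(t)\leq\lambda\},\qquad\delta=2mr\lambda>0.\]
Chebyshev's inequality gives $|J\setminus J'|\leq r/8$. Thus $J'$ meets both $E$ and $I\setminus E$, and assumption~2 yields $|w-c|\leq\delta$ on $J'$. Moreover $|J'|\geq r$, and $\lambda\leq256\,k^*$ on $J$. Therefore
\[\delta\leq512\,m\int_{J'}k^*\,dt\leq512\,m\,\nu([c-\delta,c+\delta]).\]
The first inequality also shows that $\delta\to0$ as $r\to0$.

Let $V\supset Y$ be open. Each $c\in Y_m$ is the centre of such an interval $[c-\delta,c+\delta]$ contained in $V$. By the $5r$-covering lemma, the outer measure of $Y_m$ is at most $5120\,m\,\nu(V)$. As $\nu(V)$ can be made arbitrarily small, each $Y_m$ is null, and so is $Y$.
\end{proof}

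\section*{Appendix C}

Both proofs below use the usual localization. Truncations of $u\in W^{1,\vp}(\Omega)$ converge to $u$ in norm. By the Meyers--Serrin partition of unity, $u\in H^{1,\vp}(\Omega)$ therefore follows once $\zeta T_ku\in H^{1,\vp}(\Omega)$ for all $k$ and all $\zeta\in C_c^\infty(\Omega)$. Also, Lipschitz functions on $\rn$ belong to $H^{1,\vp}(\Omega)$, by mollification and dominated convergence.

\begin{proof}[Proof of Theorem~\ref{theo:fug}]
\textbf{Step 1. (a) implies (b).} This is Fuglede's argument, as in \cite{HHM,Juusti}. Take smooth $u_k\to u$ with $u_0=0$ and $\sum_k\|u_{k+1}-u_k\|_{W^{1,\vp}}<\infty$. Then
\[G_0=\sum_k\big(|u_{k+1}-u_k|+|\nabla u_{k+1}-\nabla u_k|\big)\in L^\vp(\Omega).\]
If $\int_\gamma G_0<\infty$, then $u_k\circ\gamma$ converges in $W^{1,1}(0,\ell)$, hence uniformly, to an absolutely continuous function. So $\lim_ku_k$, set to zero where there is no finite limit, is the required representative.

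\medskip

\textbf{Step 2. (b) implies (c).} Condition (c) does not depend on the representative. So let $u$ be absolutely continuous on each curve with $\int_\gamma G_0<\infty$, where $G_0\in L^\vp(\Omega)$. Take $Z_j$ and $\psi_j$ from (T1). Put $G=G_0+|\nabla\psi_j|$ on $Z_j$, and $G=\infty$ outside $\bigcup_jZ_j$.

If $\int_\gamma G<\infty$, the sets $\gamma^{-1}(Z_j)$ cover almost all of $[0,\ell]$. We have $(u\circ\gamma)'=(\psi_j\circ\gamma)'$ a.e.\ on $\gamma^{-1}(Z_j)$. Hence $|(u\circ\gamma)'|\leq G\circ\gamma$ a.e., and (c) follows.

\medskip

\textbf{Step 3. (c) implies (a).} The function $w=\zeta T_ku$ satisfies (c) with
\[G_1=(1+\sup|\zeta|)\,G+k\Lip\zeta.\]
We apply Theorem~\ref{theo:main} to $w$, with $f=\vp(x,|\xi|)$, $D=\emptyset$, and $h=\vp(x,G_1)+G_1+1$ on $\Omega$.

Let $\gamma:[a,b]\to\rn$ be an $h$-curve with $h$ finite at both ends. Taking $\xi=G_1\gamma'/|\gamma'|$ in (C2) gives $G_1(\gamma)|\gamma'|\leq1$ a.e.\ where $\gamma'\neq0$. If $\gamma$ stays in $\Omega$, then (c) yields
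\begin{equation}\label{nocross}
|w(\gamma(b))-w(\gamma(a))|\leq b-a.
\end{equation}
Suppose $\gamma$ leaves $\Omega$. It moves only where $h<\infty$, and $\operatorname{supp}\zeta$ is compact in $\Omega$. So it has disjoint initial and terminal pieces in $\Omega$ whose inner endpoints lie in $\{h<\infty\}\setminus\operatorname{supp}\zeta$. Applying (c) to these two pieces gives \eqref{nocross} again.

By \eqref{nocross}, no $h$-curve crosses $w$. Hence there are uniformly bounded Lipschitz functions $w_j$ converging to $w$ in $W^{1,1}(\Omega)$ and in energy. Along a subsequence, $(w_j,\nabla w_j)$ converges a.e.\ and $\vp(x,|\nabla w_j|)$ has an integrable majorant. Doubling and dominated convergence give $w_j\to w$ in $W^{1,\vp}(\Omega)$. Thus $w\in H^{1,\vp}(\Omega)$, and (a) follows by localization.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:liminf}]
\textbf{Step 1. Reduction.} By localization we may assume that $u\in W^{1,\vp}(\Omega)$ is bounded and has compact support in $\Omega$. Since $\vp(x,t)\geq ct^p$ for $t\geq1$, we have $u\in W^{1,p}$. If $p>n$, the functions in (T4) converge to $u$ in $W^{1,\vp}(\Omega)$, so we may also assume that $u\in C^{0,1-\sigma}$. In either case
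\begin{equation}\label{osc}
\osc_{B(z,r)}u\leq Cr^{1-\sigma}.
\end{equation}

By (T3), the function
\[\Psi=\Big(\cM\big(\vp(\cdot,|\nabla u|)^{1/p}\big)\Big)^p\]
is integrable. Take $Z_j$ and $\psi_j$ from (T1). Define $G_0$ by $\vp(x,G_0(x))=\Psi(x)$, and put $G=1+G_0+|\nabla u|\in L^\vp(\Omega)$. Redefine $G=\infty$ on a Borel null set containing $\Omega\setminus\bigcup_jZ_j$ and all non-Lebesgue points of $u$.

\medskip

\textbf{Step 2. An estimate at a single scale.} Let $B=B(z,r)\subset\Omega$, $r<1$, be a ball on which the supremum in \eqref{B} is at most $m$, where $m\geq1$. We claim that
\begin{equation}\label{haj}
|u(x)-u(y)|\leq Cmr\,(G(x)+G(y))\qquad\text{for all }x,y\in B.
\end{equation}
We compare $\vp$ with its infimum over the ball, for arguments bounded by a power of $1/r$. This is the device of Diening's key estimate \cite{Diening} and of the modular approximation theorem in \cite{GSZ}.

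Let $x\in B$ with $G(x)<\infty$. Let $\kappa$ be the multiple of $|\cdot|^{1-n}\one_{B(0,2r)}$ with integral one, and define $\tau$ by
\[2\tau=\min\Big\{r^{-\sigma},\ \int_B\kappa(x-y)|\nabla u(y)|\,dy\Big\}.\]
By (T2) and \eqref{osc}, $|u(x)-u_B|\leq Cr\tau$. It remains to show that $\tau\leq mG(x)$, and for this we may assume $\tau\geq1$.

Then $\vp(y,\tau)\geq\vp(x,\tau)/m$ for $y\in B$. Since $t^{-p}\vp(y,t)$ is nondecreasing, it follows that
\[|\nabla u(y)|\leq\tau+\tau\left(\frac{m\,\vp(y,|\nabla u(y)|)}{\vp(x,\tau)}\right)^{1/p}.\]
Integrating over $B$ against $\kappa(x-y)$ and using (T3), we obtain
\[2\tau\leq\tau+\tau\left(\frac{m\Psi(x)}{\vp(x,\tau)}\right)^{1/p}.\]
Hence $\vp(x,\tau)\leq m\Psi(x)\leq\vp(x,mG(x))$, so $\tau\leq mG(x)$. This proves \eqref{haj}.

\medskip

\textbf{Step 3. Passing to curves.} Let $\gamma:[0,\ell]\to\Omega$ be parametrized by arc length, with $\int_\gamma G<\infty$. We apply Lemma~B to $w=u\circ\gamma$ and $k=G\circ\gamma$ on $(0,\ell)$. Assumption~1 holds with $T_j=\gamma^{-1}(Z_j)\cap(0,\ell)$ and $w_j=\psi_j\circ\gamma$. Assumption~2 follows from \eqref{B} and \eqref{haj} at $z=\gamma(t_0)$. Therefore
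\begin{equation}\label{essosc}
\operatorname{ess\,sup}u\circ\gamma-\operatorname{ess\,inf}u\circ\gamma\leq\int_\gamma G.
\end{equation}

It remains to recover the values at the endpoints. By Fubini's theorem and absolute continuity on lines, there is a Borel null set $N$ such that every $x\in\Omega\setminus N$ has the following property. On a short segment through $x$ parallel to the first axis, $G$ is integrable and $u$ agrees a.e.\ with a continuous function whose value at $x$ is $u(x)$.

Let $\gamma$ join $x,y\in\Omega\setminus N$, with $\int_\gamma G<\infty$. Prolong it at both ends along these segments, apply \eqref{essosc}, and let the added length tend to zero. We get $|u(x)-u(y)|\leq\int_\gamma G$. After setting $G=\infty$ on $N$, this is condition (c) of Theorem~\ref{theo:fug}. Hence $u\in H^{1,\vp}(\Omega)$.
\end{proof}

\end{document}
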